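\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}_\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}

\title{Characterizations of global controllability for the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the large-time global null controllability of
$y_t-\Delta y=f(y)+\ind u$, where $f$ is odd and superlinearly absorbing at infinity, in every dimension and for every open control region $\omega$. It is equivalent to global complete stabilizability, and to the positivity of all steady states produced by some constant control. For the Allen--Cahn equation with thin interfaces, the criterion leads to a geometric control condition expressed through mean curvature. In particular, the one-dimensional result of Coron and Tr\'elat for odd nonlinearities fails in every higher dimension. We give two extensions. First, the same criterion decides whether the equation driven by one localized Brownian motion is exponentially mixing or has several invariant measures. Second, with fractional diffusion every control region gives global complete stabilizability. The proofs combine weak observability inequalities with Borsuk's theorem.
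\end{abstract}

{\bf Keywords.} Allen--Cahn equation, global null controllability, complete stabilizability, weak observability inequality, mean curvature
\vskip 5pt
{\bf AMS subject classifications.} 93B05, 93C20, 93D15, 35K57, 60H15

\section{Introduction}

\subsection{Control system and notation}
A reaction-diffusion equation with several stable phases is locally controllable near each of its equilibria. Its global controllability is more delicate, because a control acting on a subregion must remove a stable phase from the whole domain. We study this question for the system
\begin{equation}\label{sys}
y_t-\Delta y=f(y)+\ind u\quad\text{in }(0,+\infty)\times M,
\end{equation}
under the following assumptions:
\begin{enumerate}
\item[$(H_1)$] $M$ is a compact connected smooth Riemannian manifold of dimension $d\geq1$. Its boundary is smooth and may be empty; on it we impose the Neumann condition. The set $\omega\subset M$ is open and nonempty.
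\item[$(H_2)$] The function $f\in C^2(\R)$ is odd, and there are $c,R>0$ and $p>1$ such that $f(s)\leq-cs^p$ for $s\geq R$.
\end{enumerate}
The closure of a smooth bounded domain of $\R^d$ satisfies $(H_1)$. The main example of $(H_2)$ is the Allen--Cahn nonlinearity
\begin{equation}\label{AC}
f(s)=\eps^{-2}F(s),\qquad F(s):=s-s^3,\qquad \eps>0,
\end{equation}
for which we take $R=2$.

Let $X:=C(M)$, with the supremum norm $\|\cdot\|$ and open balls $B(a,r)$. Real numbers are identified with constant functions. A \emph{control} is a function $u$ which lies in $L^\infty((0,T)\times M)$ for each $T>0$. The mild solution of \eqref{sys} starting from $y_0\in X$ is denoted by $y(\cdot;u,y_0)$; it belongs to $C([0,+\infty);X)$. A function $b\in X$ is a \emph{steady state with control} $\theta\in L^\infty(M)$ if it is a weak solution of
\begin{equation}\label{steady}
-\Delta b=f(b)+\ind\theta .
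\end{equation}

\subsection{Aim and motivation}
We consider three global properties of \eqref{sys}.
\begin{enumerate}
\item[$(a_1)$] It is \emph{asymptotically null controllable} if each $y_0\in X$ admits a control with $\|y(t;u,y_0)\|\to0$ as $t\to+\infty$.
\item[$(a_2)$] It is \emph{globally completely stabilizable} (in the open-loop sense) if, for each $\mu>0$, there is $C>0$ such that each $y_0\in X$ admits a control with $\|y(t;u,y_0)\|\leq Ce^{-\mu t}\|y_0\|$ for all $t\geq0$.
\item[$(a_3)$] It is \emph{uniformly null controllable} if there are $T,m>0$ such that each $y_0\in X$ admits a control with $|u|\leq m$ and $y(T;u,y_0)=0$.
\end{enumerate}
The following is known, for various boundary conditions.
\begin{enumerate}
\item[$(b_1)$] If $sf(s)<0$ for $s\neq0$, then the free solutions tend to zero uniformly, and $(a_3)$ holds for every $\omega$. The control time cannot be small in general \cite{AT}. This does not cover \eqref{AC}, where zero is unstable and its Morse index tends to infinity as $\eps\to0$.
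\item[$(b_2)$] On an interval with boundary control, Coron and Tr\'elat \cite{CT} proved that one can pass, in large time, between any two steady states in the same connected component of the set of steady states. They also showed that this set is connected when $f$ is odd. The latter fact rests on the phase portrait of an ordinary differential equation.
\item[$(b_3)$] A given path of steady states can be followed in any dimension \cite{PZ}. For bistable equations controlled on the whole boundary of a Euclidean domain, such paths were built from radial solutions in \cite{RZ}.
\end{enumerate}
For a general control region there is no reduction to an ordinary differential equation. To our knowledge, the higher-dimensional counterpart of $(b_2)$ has remained open:
\begin{itemize}
\item Let $d\geq2$. Is the Allen--Cahn equation globally null controllable in large time from every open set? If not, from which sets?
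\end{itemize}
We answer the first question in the negative, and the second by a necessary and sufficient condition.

\subsection{Main results}
With the convention $\inf\emptyset=+\infty$, let
\begin{equation}\label{mstar}
m_*:=\inf\{m>0:\ \text{every solution of }-\Delta b=f(b)+m\ind\text{ is positive on }M\}.
\end{equation}

\begin{theorem}\label{th1}
Under $(H_1)$ and $(H_2)$, the four properties below are equivalent:
\begin{enumerate}
\item[(i)] The system \eqref{sys} is asymptotically null controllable.
\item[(ii)] The system \eqref{sys} is globally completely stabilizable.
\item[(iii)] The system \eqref{sys} is uniformly null controllable.
\item[(iv)] $m_*<+\infty$.
\end{enumerate}
Moreover, $m_*$ is the critical size of the controls. If $m>m_*$, then $(a_3)$ holds with the bound $m$. If $0<m<m_*$, then no control with $|u|\leq m$ makes $y(t;u,-R)$ tend to zero.
\end{theorem}

For \eqref{AC} with small $\eps$, condition (iv) has a geometric meaning. Where a smooth function $\phi$ has nonzero gradient, let $H_\phi:=\operatorname{div}(\nabla\phi/|\nabla\phi|)$ be the mean curvature of its level sets.

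\begin{definition}\label{def}
Let $h\in\R$. A nonempty closed set $Z\subset M$ is an \emph{$h$-set} if $H_\phi(z)\leq h$ whenever $z\in Z\setminus\partial M$, $\phi$ is smooth near $z$, $\nabla\phi(z)\neq0$, and $\phi|_Z$ has a local maximum at $z$.
\end{definition}

The closure of a smooth domain is an $h$-set exactly when its boundary in $M\setminus\partial M$ has mean curvature at most $h$. (Our sign convention gives Euclidean balls positive mean curvature.) Closed minimal hypersurfaces are $0$-sets.

\begin{theorem}\label{th2}
Assume $(H_1)$, and let $f$ be given by \eqref{AC}.
\begin{enumerate}
\item[(i)] Suppose that $\partial M=\emptyset$ and that $\omega$ meets every $0$-set. Then $m_*<+\infty$ for all small $\eps$.
\item[(ii)] Suppose that $\overline\omega$ is disjoint from an $h$-set $Z$ which contains a neighborhood of $\partial M$. Suppose also that either $h<0$, or $h=0$ and $M$ has positive Ricci curvature. Then, for all small $\eps$, we have $m_*=+\infty$ and
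\begin{equation}\label{trap}
y(t;u,-1)<-1+\eps\quad\text{on }Z,\quad\text{for every control }u\text{ and every }t\geq0 .
\end{equation}
\end{enumerate}
\end{theorem}

We add several comments.
\begin{enumerate}
\item[$(c_1)$] Let $M$ be closed with positive Ricci curvature. For controllability at small $\eps$, it is then sufficient that $\omega$ meet every $0$-set, and necessary that $\overline\omega$ do so. This parallels the geometric control condition for waves \cite{BLR}, with $0$-sets in place of geodesics.
\item[$(c_2)$] The obstruction \eqref{trap} holds without any constraint on the size of the control or of the state. When $d\geq2$, it applies to every sufficiently small interior ball $\omega$.
\item[$(c_3)$] For \eqref{AC}, condition (iv) is also equivalent to the possibility of steering the phase $-1$ arbitrarily close to the phase $+1$. Indeed, by Lemma \ref{lem-min} below, (iv) says that a positive state can be reached from $-1$, and positive free solutions converge to $+1$.
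\item[$(c_4)$] Theorem \ref{th1} covers every $\omega$ and every $\eps$, but gives no estimate of the control time. Theorem \ref{th2} does not treat borderline geometries such as a strip in a flat torus, or interfaces which meet $\partial M$.
\end{enumerate}

\subsection{Related works and the novelty of this paper}
For nonlinearities with logarithmically superlinear growth, global controllability from arbitrary open sets was studied in \cite{FZ,LB}. Those methods do not reach power-like absorption. For bistable equations with constrained boundary controls, nontrivial steady states were identified as barriers in \cite{PTZ,RZ}. Global controllability of the harmonic map heat flow from a circle was obtained in \cite{CX}. Exponential mixing for the Allen--Cahn equation with localized white noise was recently proved in \cite{LXZ}, to our knowledge in one space dimension.

Our starting point is the idea of Liu, Wang, Xu and Yu \cite{LWXY}. A dissipative inequality, together with an observability estimate for the low modes \emph{with arbitrary constants}, yields a family of weak observability inequalities, and these characterize complete stabilizability. We apply this at every point of a connected set of steady states. Since null controllability is not needed along the way, the argument also works for fractional diffusion of low order.

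Several other ingredients are borrowed. Moving along steady states is the strategy of \cite{CT,PZ}. The separation argument in Lemma \ref{lem-cont} is familiar from global bifurcation theory \cite{Ra}. Lemma \ref{lem-null} is a standard Lebeau--Robbiano iteration \cite{LR,Ma}. Definition \ref{def} and Lemma \ref{lem-dist} are variants of White's $(m,h)$ sets and of their distance properties \cite{Wh}. Composing a one-dimensional profile with a distance function is classical in the sharp interface limit \cite{ESS}. The mixing argument uses the splitting condition of Dubins and Freedman \cite{DF}; see \cite{BS} for order-preserving stochastic PDEs.

The new points are as follows.
\begin{itemize}
\item We obtain an exact criterion for global null controllability, and the critical control amplitude, for arbitrary control regions. The phase portrait in $(b_2)$ is replaced by Borsuk's theorem, applied in an order interval.
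\item We show that controllability of the Allen--Cahn equation with thin interfaces is governed by mean curvature.
\item We characterize unique ergodicity under a localized scalar white noise in every dimension, and show that it can fail when $d\geq2$.
\end{itemize}

\subsection{The plan of this paper}
Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec2} and \ref{sec3}. Section \ref{sec4} treats random forcing and fractional diffusion. Section \ref{sec5} contains examples.

\section{The proof of Theorem \ref{th1}}\label{sec2}

We use the comparison principle freely: $y(t;u,y_0)$ is nondecreasing in $u$ and in $y_0$. The Neumann heat kernel is positive, so adding a positive constant to $u$ increases the solution strictly at every point, for every $t>0$. Let
\[
\psi(t):=(c(p-1)t)^{-1/(p-1)},\qquad R_m:=R+(m/c)^{1/p}.
\]
When $|u|\leq m$, the function $R_m+\psi(t)$ and all constants $N\geq R_m$ are supersolutions. Since $f$ is odd, it follows that
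\begin{equation}\label{bound}
\|y(t;u,y_0)\|\leq\min\big\{R_m+\psi(t),\ \max(\|y_0\|,R_m)\big\}\quad\text{when }|u|\leq m .
\end{equation}

\begin{lemma}\label{lem-min}
For each $m>0$, there is a smallest steady state $U_m$ with the constant control $m$. It satisfies $U_m\geq-R$, is nondecreasing in $m$, and has the following properties:
\begin{enumerate}
\item[(i)] For each $N\geq R$, $y(t;m,-N)$ increases to $U_m$ in $X$ as $t\to+\infty$. Hence $y(t;u,-R)\leq U_m$ whenever $|u|\leq m$ on $(0,t)$.
\item[(ii)] If $U_m\geq0$, then $U_m>0$.
\item[(iii)] As $m\to+\infty$, $U_m\to+\infty$ uniformly on compact subsets of $\omega\setminus\partial M$.
\end{enumerate}
In particular, $U_m>0$ for $m>m_*$, and $\min U_m<0$ for $0<m<m_*$.
\end{lemma}

\begin{proof}
The constant $-N$ is a subsolution, so $y(t;m,-N)$ is nondecreasing in $t$. By \eqref{bound} and parabolic smoothing, the orbit is precompact in $X$. Thus it converges to a steady state with control $m$.

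Let $b$ be any such steady state. Then $b\geq y(t;0,b)\geq-R-\psi(t)$ for all $t>0$. Hence $b\geq-R$, and so $b\geq y(t;m,-N)$ for all $t$. The limit above is therefore the smallest steady state. This proves (i), and the monotonicity in $m$ follows by comparison.

If $U_m\geq0$, then $U_m=y(1;m,U_m)>y(1;0,0)=0$, which is (ii).

Finally, let $0\leq\chi\in C_c^\infty(\omega\setminus\partial M)$. For large $m$, the function $-R+t\chi$ is a subsolution with control $m$ on $0\leq t\leq1$. Hence $U_m\geq-R+\chi$, and (iii) follows.
\end{proof}

The next lemma is contained in \cite[Theorems 1.1 and 4.1]{LWXY}.

\begin{lemma}\label{lem-LWXY}
Let $A$ generate a $C_0$-semigroup $S(t)$ on a Hilbert space $\mathcal H$, let $\mathcal B\in\mathcal L(\mathcal H)$, and let $P_k$, $k\geq1$, be orthogonal projections. Suppose that there are constants $C_k$ such that, for all $\varphi\in\mathcal H$ and $t\geq0$,
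\begin{equation}\label{trunc}
\begin{gathered}
\|(I-P_k)S(t)^*\varphi\|_{\mathcal H}\leq e^{-kt}\|\varphi\|_{\mathcal H},\\
\|P_kS(1)^*\varphi\|_{\mathcal H}^2\leq C_k\int_0^1\|\mathcal B^*P_kS(s)^*\varphi\|_{\mathcal H}^2\,ds .
\end{gathered}
\end{equation}
Then, for each $\mu>0$, there are $C,D>0$ such that the weak observability inequality
\[
\|S(T)^*\varphi\|_{\mathcal H}\leq D\|\mathcal B^*S(\cdot)^*\varphi\|_{L^2(0,T;\mathcal H)}+Ce^{-\mu T}\|\varphi\|_{\mathcal H}
\]
holds for all $T>0$ and $\varphi\in\mathcal H$. Consequently, for each $\mu>0$, there are $K\in\mathcal L(\mathcal H)$ and $C'>0$ such that the semigroup $S_K(t)$ generated by $A+\mathcal BK$ has norm at most $C'e^{-\mu t}$.
\end{lemma}

From it we obtain one feedback which stabilizes all steady states in a small ball.

\begin{lemma}\label{lem-loc}
Let $a\in X$ and $\mu,\eta>0$. There are $r,C>0$ with the following property. If $b\in B(a,r)$ is a steady state with control $\theta$, and $y_0\in B(a,r)$, then some control with $|u-\theta|\leq\eta$ gives
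\[
\|y(t;u,y_0)-b\|\leq Ce^{-\mu t}\|y_0-b\|\quad\text{for all }t\geq0 .
\]
\end{lemma}

\begin{proof}
Take $\mathcal H:=L^2(M)$, $A:=\Delta+f'(a)$ and $\mathcal B:=\ind e^{\Delta}$. The operator $A$ is self-adjoint and bounded above, with compact resolvent. Let $P_k$ be its spectral projection for $[-k,+\infty)$. The first inequality in \eqref{trunc} is then clear.

Suppose that $\mathcal B^*P_kS(s)\varphi=0$ for $0<s<1$. The operator $e^\Delta$ is injective and distinct exponentials are linearly independent, so each eigencomponent of $P_k\varphi$ vanishes on $\omega$. By elliptic unique continuation \cite{Ar}, $P_k\varphi=0$. Since $P_k$ has finite rank, the second inequality in \eqref{trunc} follows.

Let $K$ be given by Lemma \ref{lem-LWXY} for the rate $\mu+1$. The operators $S(t)$, $0\leq t\leq1$, are uniformly bounded on $L^\infty$, while $S(1)$ and $\mathcal BK$ are bounded from $L^2$ to $L^\infty$. With $t_0:=\max(t-1,0)$, the formula
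\[
S_K(t)=S(t-t_0)S_K(t_0)+\int_{t_0}^tS(t-s)\mathcal BKS_K(s)\,ds
\]
therefore gives $\|S_K(t)\|_{\mathcal L(L^\infty)}\leq C_1e^{-(\mu+1)t}$ for some $C_1\geq1$.

Apply the feedback $u=\theta+e^\Delta Kz$, where $z:=y-b$. Then
\[
z'=(A+\mathcal BK)z+\mathcal N,\qquad \mathcal N:=f(b+z)-f(b)-f'(a)z .
\]
If $r$ is small, then $\|\mathcal N\|\leq\|z\|/C_1$ as long as $\|z\|\leq3C_1r$. During that time, Duhamel's formula and Gronwall's inequality give
\[
\|z(t)\|\leq C_1e^{-\mu t}\|z(0)\|\leq2C_1r .
\]
By continuity, this holds for all $t\geq0$. After decreasing $r$, we also have $|u-\theta|\leq\eta$.
\end{proof}

\begin{lemma}\label{lem-chain}
Let $\mathcal C\subset X$ be a connected set of steady states, let $b,b'\in\mathcal C$, and let $\delta,\eta>0$. There are a neighborhood of $b$ and a time $T$ such that each state in this neighborhood can be steered into $B(b',\delta)$ at time $T$. If the controls of the states in $\mathcal C$ are bounded by $m$, one can take $|u|\leq m+\eta$.
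\end{lemma}

\begin{proof}
The balls given by Lemma \ref{lem-loc}, with $a\in\mathcal C$ and $\mu=1$, form an open cover of $\mathcal C$. By connectedness, there are points $b=b_0,b_1,\dots,b_n=b'$ of $\mathcal C$ and balls $B_1,\dots,B_n$ of the cover such that $b_{j-1},b_j\in B_j$. Put $B_{n+1}:=B(b',\delta)$.

All states in $B_j$ can be driven towards $b_j$ at a uniform exponential rate. Since $b_j$ lies in the open set $B_{j+1}$, they are all in $B_{j+1}$ after a common time. It remains to concatenate these $n$ controls.
\end{proof}

The following lemma provides the connected set. It is the main use of the oddness of $f$.

\begin{lemma}\label{lem-cont}
If $U_m>0$, then $0$ and $U_m$ belong to a connected set of steady states whose controls are constants in $[-m,m]$.
\end{lemma}

\begin{proof}
Write $U:=U_m$. Choose $\lambda>0$ such that $g(s):=f(s)+\lambda s$ is nondecreasing on $[-\|U\|,\|U\|]$. For $\theta\in[-m,m]$ and $v\in X$, let
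\[
G(\theta,v):=(\lambda-\Delta)^{-1}\big(g(\hat v)+\theta\ind\big),\qquad \hat v:=\max(-U,\min(v,U)).
\]
The map $G$ is continuous, compact and odd in $(\theta,v)$. The resolvent preserves order and $G(m,U)=U$, so $|G(\theta,v)|\leq U$. Hence
\[
\Sigma:=\{(\theta,v)\in[-m,m]\times X:\ v=G(\theta,v)\}
\]
is a compact symmetric set, and it consists of the solutions of \eqref{steady} with constant $\theta\in[-m,m]$ and $|v|\leq U$. Since $U$ is the \emph{smallest} steady state with control $m$, the only points of $\Sigma$ with $|\theta|=m$ are $\pm(m,U)$.

Suppose that the connected component of $(0,0)$ in $\Sigma$ does not contain $(m,U)$. By symmetry, it does not contain $-(m,U)$ either. In a compact metric space, the component of a point is the intersection of the open and closed subsets containing that point. So some open and closed subset $\Sigma_0$ of $\Sigma$ contains $(0,0)$ and neither of $\pm(m,U)$. Replacing it by $\Sigma_0\cap(-\Sigma_0)$, we may assume that it is symmetric.

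Let $O$ be the open $\delta$-neighborhood of $\Sigma_0$ in $\R\times X$. It is a bounded symmetric neighborhood of the origin. For small $\delta$,
\[
\overline O\subset(-m,m)\times X\quad\text{and}\quad\partial O\cap\Sigma=\emptyset .
\]
The map
\[
\Psi(\theta,v):=(\theta,v)-(\theta,G(\theta,v))=(0,\,v-G(\theta,v))
\]
is an odd compact perturbation of the identity, with no zero on $\partial O$. By Borsuk's theorem \cite[Section 8]{De}, the Leray--Schauder degree $\deg(\Psi,O,0)$ is odd. Hence $\Psi(O)$ contains a neighborhood of the origin of $\R\times X$. This is impossible, because $\Psi(O)\subset\{0\}\times X$.

Thus the component of $(0,0)$ contains $(m,U)$. Its projection on $X$ is the required set.
\end{proof}

The last lemma is the usual local null controllability. We include a short proof in our setting.

\begin{lemma}\label{lem-null}
For each $\eta>0$, there is $\delta>0$ such that each $y_0\in B(0,\delta)$ admits a control with $|u|\leq\eta$ and $y(1;u,y_0)=0$.
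\end{lemma}

\begin{proof}
For $\Lambda\geq1$, let $\Pi$ be the spectral projection of $-\Delta$ for $[0,\Lambda^2]$. On its range, we have the spectral inequality $\|\varphi\|_{L^2(M)}\leq e^{C\Lambda}\|\varphi\|_{L^2(\omega)}$, with $C$ independent of $\Lambda$ (see \cite{BM}, which includes the Neumann case). So $\Gamma:=\Pi\ind\Pi$ has an inverse of norm at most $e^{2C\Lambda}$ there.

Let $S(t):=e^{t(\Delta+f'(0))}$ and $\tau:=\Lambda^{-1/2}$. Take
\[
u(t):=-\tau^{-1}\Gamma^{-1}S(t)\Pi y_0\ \text{ on }(0,\tau),\qquad u:=0\ \text{ on }(\tau,3\tau).
\]
The solution $z$ of the linearized equation, with this control and $z(0)=y_0$, satisfies $\Pi z(\tau)=0$. Its $L^2$ norm therefore gains a factor $Ce^{-\Lambda^{3/2}}$ on $(\tau,2\tau)$. We pass to supremum norms by $\|e^{t\Delta}\|_{L^2\to L^\infty}\leq Ct^{-d/4}$, $t\leq1$, which also gives $\|\Pi\|_{L^2\to L^\infty}\leq C\Lambda^{d/2}$. We estimate $y-z$ by Gronwall's inequality, using $|f(s)-f'(0)s|\leq Cs^2$ on $[-1,1]$. This yields $C_0>0$, independent of $\Lambda$, such that
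\[
|u|\leq e^{C_0\Lambda}\|y_0\|,\qquad
\|y(3\tau;u,y_0)\|\leq e^{C_0\Lambda}\big(e^{-\Lambda^{3/2}}\|y_0\|+\|y_0\|^2\big),
\]
whenever $\|y_0\|\leq e^{-C_0\Lambda}$.

For large $\Lambda$, a state of norm at most $e^{-4C_0\Lambda}$ is thus sent to a state of norm at most $e^{-4C_0(3\Lambda/2)}$, by a control with $|u|\leq\eta$. Iterate with $\Lambda_j:=(3/2)^j\Lambda_0$. If $\Lambda_0$ is large, the total time $\sum_j3\Lambda_j^{-1/2}$ is less than $1$. By continuity, the solution vanishes at that time, and we set $u=0$ afterwards.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th1}]
There are four steps.

\vskip 5pt
\noindent{\it Step 1. We prove $(iii)\Rightarrow(ii)\Rightarrow(i)$.}
\vskip 5pt
Fix $\mu>0$, and let $r$ be given by Lemma \ref{lem-loc} with $a=0$ and $\eta=1$. If $\|y_0\|<r$, that lemma with $b=0$ gives the estimate in $(a_2)$. If $\|y_0\|\geq r$, we use the null control of $(a_3)$, extended by zero. By \eqref{bound}, the solution is bounded by $\max(1,R_m/r)\|y_0\|$ on $[0,T]$, and it vanishes afterwards. This proves (ii), which clearly implies (i).

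\vskip 5pt
\noindent{\it Step 2. We prove $(i)\Rightarrow(iv)$ and the last assertion of the theorem.}
\vskip 5pt
We have $y(1;1,0)>0$, so $y(1;1,v)>0$ for all $v$ near $0$ in $X$. By (i), some bounded control therefore steers $-R$ to a positive state in finite time. Lemma \ref{lem-min}(i) gives $U_m>0$ for some $m$, which is (iv).

Similarly, if $|u|\leq m$ and $y(t;u,-R)\to0$, then $U_m\geq0$, and hence $m\geq m_*$.

\vskip 5pt
\noindent{\it Step 3. For $m>m_*$, one control brings all initial states close to $U_m$.}
\vskip 5pt
Let $N:=R_m+\psi(1)$. By Lemma \ref{lem-min}, there is $T_1$ with $y(T_1;m,-N)>0$. Take $u=-m$ on $(0,1+T_1)$ and $u=m$ afterwards. For any $y_0$, \eqref{bound} gives $\|y(t)\|\leq N$ when $t\geq1$. By comparison and oddness,
\[
-N\leq y(1+T_1)\leq y(T_1;-m,N)=-y(T_1;m,-N)<0<U_m .
\]
Consequently,
\[
y(t;m,-N)\leq y(1+T_1+t)\leq U_m\quad\text{for all }t\geq0 .
\]
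Thus $y(t)\to U_m$ in $X$, uniformly with respect to $y_0\in X$.

\vskip 5pt
\noindent{\it Step 4. We prove $(iv)\Rightarrow(iii)$, with any bound larger than $m_*$.}
\vskip 5pt
Fix $m>m_*$ and $\eta>0$. Let $\delta$ be given by Lemma \ref{lem-null}. By Lemmas \ref{lem-cont} and \ref{lem-chain}, a neighborhood of $U_m$ can be steered into $B(0,\delta)$ in a fixed time, with $|u|\leq m+\eta$. By Step 3, all initial states reach that neighborhood at a common time. One more unit of time brings the state to zero. Since $m+\eta$ is an arbitrary number larger than $m_*$, the proof is complete.
\end{proof}

\section{The proof of Theorem \ref{th2}}\label{sec3}

Both parts use one profile, which starts near $-1$, crosses $+1$, and blows up.

\begin{lemma}\label{lem-prof}
There is $C_0>0$ such that, for each small $\eps>0$, there are $\ell\leq C_0|\log\eps|$ and a smooth even function $q$ on $(-\ell,\ell)$ with
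\[
q(0)=-1+\eps,\qquad q'>0\ \text{ on }(0,\ell),\qquad q(\ell^-)=+\infty,
\]
and
\begin{equation}\label{prof}
q''+F(q)<C_0\eps^2q'\quad\text{on }[0,\ell).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\beta\in C^\infty(\R)$ with $\beta'=-1$ on $[-1,-\frac12]$ and $\beta\equiv\beta(-1)+2$ on $[\frac12,+\infty)$. Let $q$ be the maximal solution of
\[
q''+F(q)=\eps^2\beta'(q),\qquad q(0)=q_0:=-1+\eps,\qquad q'(0)=0 .
\]
It is even, and $q''(0)>0$ for small $\eps$. With $E(s):=(1-s^2)^2/4$, it satisfies $(q')^2=2P(q)$, where
\[
P(s):=E(s)-E(q_0)+\eps^2(\beta(s)-\beta(q_0)).
\]
Note that $E(q_0)\leq\eps^2$, and that $P'(s)\geq\frac34(1+s)-\eps^2\geq\frac12(1+s)$ on $[q_0,-\frac12]$. So, for small $\eps$,
\[
P(s)\geq
\begin{cases}
\frac14\big((1+s)^2-\eps^2\big),& q_0\leq s\leq-\frac12,\\
\frac18,& |s|\leq\frac12,\\
E(s)+\eps^2,& s\geq\frac12 .
\end{cases}
\]
Hence $q$ increases to $+\infty$ over the length $\ell=\int_{q_0}^\infty(2P(s))^{-1/2}ds=O(|\log\eps|)$.

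Where $q\leq-\frac12$, the left side of \eqref{prof} is negative. Where $|q|\leq\frac12$, it is $O(\eps^2)$, while $q'\geq\frac12$. Where $q\geq\frac12$, it vanishes, while $q'>0$. This proves \eqref{prof}.
\end{proof}

Below, $q^{-1}$ denotes the inverse of the restriction of $q$ to $[0,\ell)$.

\begin{lemma}\label{lem-dist}
Let $Z\neq M$ be an $h$-set containing a neighborhood of $\partial M$, let $\rho:=\dist(\cdot,Z)$, and suppose that $\Ric\geq k$, where $k\in\R$. There is $r_0>0$ with the following property. If $0<\rho(x)<r_0$, and a smooth function $\phi$ satisfies $\phi\leq\rho$ near $x$ and $\phi(x)=\rho(x)$, then
\[
|\nabla\phi(x)|=1\quad\text{and}\quad\Delta\phi(x)\leq h-k\rho(x).
\]
\end{lemma}

\begin{proof}
Take $r_0$ smaller than the distance to $\partial M$ and the injectivity radius, at all points of $\overline{M\setminus Z}$. Let $r:=\rho(x)$, and let $\gamma:[0,r]\to M$ be the unit speed minimizing geodesic from a nearest point $z\in Z$ to $x$. The smooth function $\dist(\cdot,z)$ touches $\phi$ from above at $x$. Hence
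\begin{equation}\label{rad}
\nabla\phi(x)=\gamma'(r),\qquad\nabla^2\phi(\gamma'(r),\gamma'(r))\leq0 .
\end{equation}

Let $L:T_zM\to T_xM$ be parallel transport along $\gamma$. Near $z$, define
\[
\Theta:=\exp_x\circ L\circ\exp_z^{-1},\qquad D(z'):=\dist(z',\Theta(z')),\qquad\tilde\phi:=\phi\circ\Theta-D .
\]
Then $\tilde\phi\leq0=\tilde\phi(z)$ on $Z$ near $z$. Let $e_1,\dots,e_{d-1}$ be an orthonormal basis of $\gamma'(0)^\perp$. The first and second variation formulas for length, applied to parallel fields along $\gamma$, give
\[
\nabla D(z)=0,\qquad\sum_i\nabla^2D(e_i,e_i)\leq-\int_0^r\Ric(\gamma',\gamma')\,ds\leq-kr .
\]
Thus $\nabla\tilde\phi(z)=\gamma'(0)$. By Definition \ref{def} and \eqref{rad},
\[
h\geq H_{\tilde\phi}(z)=\sum_i\nabla^2\tilde\phi(e_i,e_i)\geq\sum_i\nabla^2\phi(Le_i,Le_i)+kr\geq\Delta\phi(x)+kr .\qedhere
\]
\end{proof}

\begin{proof}[The proof of Theorem \ref{th2}]
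We treat the two assertions in turn.

\vskip 5pt
\noindent{\it Step 1. We prove (i).}
\vskip 5pt
Suppose that $m_*=+\infty$ along a sequence $\eps_n\to0$. By Lemma \ref{lem-min}(iii), we can choose $m_n$ so large that the steady state $v_n:=U_{m_n}$, for $\eps=\eps_n$, exceeds $1$ on $\{\dist(\cdot,M\setminus\omega)\geq1/n\}$. Since $v_n$ is not positive, the compact set
\[
Z_n:=\{v_n\leq1-\eps_n\}
\]
is nonempty. Along a subsequence, $Z_n$ converges in the Hausdorff distance to a nonempty closed set $Z\subset M\setminus\omega$.

By hypothesis, $Z$ is not a $0$-set. So there are $z$ and $\phi$ as in Definition \ref{def}, with $\phi(z)=0$ and $H_\phi(z)>0$. Subtracting $\dist(\cdot,z)^4$ from $\phi$, we may assume that the local maximum is strict. Let $\rho$ be the signed distance to $\{\phi=0\}$, with the sign of $\phi$. Then $\Delta\rho(z)=H_\phi(z)$. Hence there are a small closed ball $B_0$ centered at $z$ and $a,\kappa>0$ such that $\rho$ is smooth on $B_0$ and
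\[
|\nabla\rho|=1,\quad\Delta\rho\geq\kappa\ \text{ on }B_0,\qquad\rho\leq-3a\ \text{ on }Z\cap\partial B_0 .
\]

Fix a large $n$, write $\eps=\eps_n$, and take $q$ and $\ell$ from Lemma \ref{lem-prof}. We may assume that $\eps\ell<a$ and $C_0\eps<\kappa$. We may also assume that $\rho<-2a$ on $Z_n\cap\partial B_0$, and that $\rho>-a$ at some point of $Z_n\cap B_0$. Let
\[
s:=\max_{Z_n\cap B_0}\big(\rho+\eps q^{-1}(-v_n)\big),
\]
and let $x_0$ be a maximum point. Since $s>-a$ and $\eps q^{-1}<a$, the point $x_0$ lies in the interior of $B_0$.

The function $w:=-q((s-\rho)/\eps)$ is smooth near $x_0$, and $w(x_0)=v_n(x_0)$. Moreover, $w\leq v_n$ near $x_0$. On $Z_n$, this follows from the definition of $s$; outside $Z_n$, we have $w\leq1-\eps<v_n$. At $x_0$, the argument of $q$ belongs to $[0,\ell)$, so \eqref{prof} gives
\[
\eps^2\Delta w+F(w)=-q''-F(q)+\eps q'\Delta\rho>(\kappa-C_0\eps)\eps q'\geq0 .
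\]
On the other hand, $\eps^2\Delta v_n+F(v_n)\leq0$ in the weak sense. Therefore $v_n-w$ is strictly superharmonic near $x_0$ and has a local minimum there. This contradiction proves (i).

\vskip 5pt
\noindent{\it Step 2. We prove (ii).}
\vskip 5pt
Now let $\rho:=\dist(\cdot,Z)$. Let $k$ be a lower bound for the Ricci curvature, taken positive if $h=0$. In both cases of (ii), there are $a,\kappa>0$ such that
\[
2a<\min(r_0,\dist(Z,\omega)),\qquad h-kr\leq-\kappa\ \text{ for }a\leq r\leq2a .
\]
Let $\eps$ be so small that $\eps\ell<a$ and $C_0\eps<\kappa$. On the open set $O:=\{\rho<a+\eps\ell\}$, which is disjoint from $\overline\omega$, define
\[
Q:=q\big((\rho-a)_+/\eps\big).
\]
Fix $m>0$ and let $y:=y(\cdot;m,-1)$. We claim that $y(t)<Q$ on $O$ for all $t\geq0$.

The claim holds at $t=0$. The solution is bounded, while $Q\to+\infty$ as $\rho\to a+\eps\ell$. So, if the claim fails, there is a first contact point $(t_0,x_0)$, with $t_0>0$ and $x_0\in O$. The solution is smooth near this point, and
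\begin{equation}\label{contact}
\eps^2\Delta y+F(y)=\eps^2y_t\geq0\quad\text{at }(t_0,x_0).
\end{equation}
There are three cases.

If $\rho(x_0)<a$, then $y(t_0)$ has the local maximum $-1+\eps$ at $x_0$. Thus $\Delta y\leq0$ there. This is also true when $x_0\in\partial M$, since the Neumann condition makes the whole gradient vanish. As $F(-1+\eps)<0$, we contradict \eqref{contact}.

If $\rho(x_0)=a$, let $z\in Z$ be a nearest point to $x_0$. Since $\rho\leq\dist(\cdot,z)$ and $q$ is even, the smooth function $q((\dist(\cdot,z)-a)/\eps)$ touches $y(t_0)$ from above at $x_0$. By \eqref{prof},
\[
\eps^2\Delta y+F(y)\leq q''(0)+F(q(0))<0,
\]
which contradicts \eqref{contact}.

If $\rho(x_0)>a$, then $\phi:=a+\eps q^{-1}(y(t_0))$ is smooth near $x_0$ and touches $\rho$ from below there. By Lemma \ref{lem-dist} and \eqref{prof},
\[
\eps^2\Delta y+F(y)=q''+F(q)+\eps q'\Delta\phi<(C_0\eps-\kappa)\eps q'<0,
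\]
which again contradicts \eqref{contact}.

The claim is proved. Since $Q=-1+\eps$ on $Z$ and $m$ is arbitrary, comparison gives \eqref{trap}. It also gives $U_m\leq-1+\eps$ on $Z$ for all $m$, so $m_*=+\infty$.
\end{proof}

\section{Extensions}\label{sec4}

\subsection{The case that the control is a white noise}
Let $W$ be a real Brownian motion and let $\sigma>0$. We consider
\begin{equation}\label{spde}
dY=(\Delta Y+f(Y))\,dt+\sigma\ind\,dW,
\end{equation}
and denote by $Y(t;y_0)$ its solution starting from $y_0\in X$.

\begin{theorem}\label{th3}
Assume $(H_1)$ and $(H_2)$.
\begin{enumerate}
\item[(i)] If $m_*<+\infty$, then \eqref{spde} has exactly one invariant probability measure on $X$, and there are $C,\gamma>0$ such that
\begin{equation}\label{mix}
\mathbb E\|Y(t;a)-Y(t;b)\|_{L^1(M)}\leq Ce^{-\gamma t}\quad\text{for all }a,b\in X,\ t\geq1 .
\end{equation}
In particular, the law of $Y(t;a)$ converges to this measure exponentially fast, uniformly in $a$, in the Wasserstein distance associated with the $L^1$ norm.
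\item[(ii)] If $m_*=+\infty$, then \eqref{spde} has at least two invariant probability measures on $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
There are three steps.

\vskip 5pt
\noindent{\it Step 1. We solve the equation path by path.}
\vskip 5pt
Let $\mathcal W_T$ be the closure, in $C^{1/4}([0,T])$, of the smooth functions vanishing at $0$. The law of $\sigma W$ is carried by $\mathcal W_T$ and has full support there. For smooth $w\in\mathcal W_T$, integration by parts gives
\begin{align*}
\xi_w(t)&:=\int_0^te^{(t-s)\Delta}\ind\,w'(s)\,ds\\
&\phantom{:}=w(t)e^{t\Delta}\ind+\int_0^t(w(s)-w(t))\,\Delta e^{(t-s)\Delta}\ind\,ds .
\end{align*}
Since $\|\Delta e^{t\Delta}\|_{\mathcal L(L^\infty)}\leq C/t$, the map $w\mapsto\xi_w$ extends to a bounded operator from $\mathcal W_T$ to $C([0,T];X)$.

The solution of \eqref{spde} is $Y=\xi_w+v$, where $w=\sigma W$ and $v_t-\Delta v=f(v+\xi_w)$. Put $\zeta:=\sup_{[0,T]}\|\xi_w\|$. The function $R+\zeta+\psi(t)$ and all constants larger than $R+\zeta$ are supersolutions of the equation for $v$, and their negatives are subsolutions. Hence the solution is global and
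\begin{equation}\label{down}
\|Y(t;y_0)\|\leq R+\psi(t)+2\zeta\quad\text{for }0<t\leq T .
\end{equation}
It depends continuously on $(y_0,w)\in X\times\mathcal W_T$, is nondecreasing in $y_0$, and equals $y(t;w',y_0)$ when $w$ is smooth. In particular, it defines a Feller semigroup $\mathcal P_t$ on $X$.

The laws of $Y(t;y_0)$, $t\geq2$, are tight. Indeed, apply \eqref{down} starting from time $t-2$, and write Duhamel's formula on $[t-1,t]$. The stochastic convolution has a law independent of $t$. By parabolic smoothing, the other terms lie in a fixed compact subset of $X$ with probability close to one. Thus the Krylov--Bogoliubov averages, from any initial state, have an invariant limit point.

\vskip 5pt
\noindent{\it Step 2. We prove (i).}
\vskip 5pt
Let $m>m_*$ and $N:=R+\psi(1)+2$. Choose $T_1$ with $y(T_1;m,-N)>0$, and let $T:=1+T_1$. With some probability $\varrho>0$, we have $\|\xi_w\|\leq1$ on $[0,1]$, and the increments of $w$ on $[1,T]$ are so close to $t\mapsto mt$ that they steer $-N$ to a positive state. By \eqref{down} and comparison, $Y(T;y_0)\geq0$ for all $y_0$ on this event. By symmetry, $Y(T;y_0)\leq0$ for all $y_0$ on an event of the same probability.

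If $\Phi:X\to[0,1]$ is continuous and nondecreasing, then so is $\mathcal P_T\Phi$, and
\[
\varrho\,\Phi(0)\leq\mathcal P_T\Phi\leq1-\varrho+\varrho\,\Phi(0).
\]
Hence $\osc(\mathcal P_T\Phi)\leq(1-\varrho)\osc\Phi$ for every bounded continuous nondecreasing $\Phi$. Iteration gives $\osc(\mathcal P_t\Phi)\leq Ce^{-\gamma t}\osc\Phi$.

Take $\Phi(a):=\mathbb E\int_MY(1;a)$, which is bounded by \eqref{down}. For $a\leq b$ and $t\geq1$, we get
\[
\mathbb E\|Y(t;b)-Y(t;a)\|_{L^1(M)}=\mathcal P_{t-1}\Phi(b)-\mathcal P_{t-1}\Phi(a)\leq Ce^{-\gamma t}.
\]
For general $a$ and $b$, both solutions lie between those starting from $\min(a,b)$ and $\max(a,b)$. This proves \eqref{mix}. Consequently, any two invariant measures agree on all bounded functions which are Lipschitz for the $L^1$ norm, and so they coincide.

\vskip 5pt
\noindent{\it Step 3. We prove (ii).}
\vskip 5pt
The compact sets $\{U_m\leq0\}$ are nonempty and decrease with $m$. Let $x_0$ be a common point. By Lemma \ref{lem-min}(i), $y(t;u,-R)(x_0)\leq0$ for every control. By the density of smooth paths, $Y(t;-R)(x_0)\leq0$ almost surely. Step 1 thus gives an invariant measure $\pi$ carried by $\{a\in X:a(x_0)\leq0\}$. Its image under $a\mapsto-a$ is also invariant.

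If these two measures were equal, every element of $\operatorname{supp}\pi$ would vanish at $x_0$. Take $a\in\operatorname{supp}\pi$. By invariance, continuity and the full support of the noise, both $y(1;0,a)$ and $y(1;1,a)$ belong to $\operatorname{supp}\pi$. But the second is strictly larger than the first at $x_0$, a contradiction.
\end{proof}

\subsection{The case of fractional diffusion}
Let $\Delta_\alpha:=-(-\Delta)^\alpha$, with $0<\alpha<1$. For $\alpha<\frac12$, the linear equation is not null controllable in general, even on the circle \cite{Ko}. The weak observability inequalities survive, and the geometric obstruction disappears.

\begin{theorem}\label{th4}
Assume $(H_1)$, $(H_2)$ and $\partial M=\emptyset$, and let $0<\alpha<1$. Then the system $y_t-\Delta_\alpha y=f(y)+\ind u$ is globally completely stabilizable, for every nonempty open set $\omega$.
\end{theorem}

\begin{proof}
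The semigroup $e^{t\Delta_\alpha}$ is the heat semigroup subordinated by the $\alpha$-stable subordinator. It is self-adjoint and Markov, with a smooth positive kernel $p_t$, and its resolvent is compact from $L^\infty$ to $X$. At a time $t\leq1$, the subordinator exceeds $1$ with probability at least a constant times $t$. The heat kernel is bounded below at times larger than $1$. Hence
\begin{equation}\label{kernel}
p_t\geq c_0t\quad\text{for }0<t\leq1,\ \text{with }c_0>0.
\end{equation}
The comparison principle, \eqref{bound}, and Lemmas \ref{lem-min} and \ref{lem-cont} hold with the same proofs. For Lemma \ref{lem-min}(iii), note that $\Delta_\alpha\chi\geq0$ outside the support of $\chi\geq0$.

\vskip 5pt
\noindent{\it Step 1. Lemmas \ref{lem-loc} and \ref{lem-chain} remain true.}
\vskip 5pt
We keep $\mathcal B=\ind e^\Delta$. Only unique continuation needs a new proof, for which we use the moment argument of \cite{FGKU}. Let $\varphi$ be an eigenfunction of $\Delta_\alpha+f'(a)$ vanishing on $\omega$. Then $\Delta_\alpha\varphi=0$ on $\omega$ as well. Put $g(t):=e^{t\Delta}\varphi$. The semigroup formula for fractional powers gives
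\[
\int_0^\infty g(t,x)\,t^{-1-\alpha}\,dt=0\quad\text{for }x\in\omega .
\]
Locally in $\omega$, the function $g$ and its derivatives are $O(e^{-c'/t})$ as $t\to0$, with $c'>0$, and they are bounded for $t\geq1$. Apply $\Delta^j$, use $\Delta^jg=\partial_t^jg$, and integrate by parts. After the substitution $\tau=1/t$, we obtain
\[
\int_0^\infty g(1/\tau,x)\,\tau^{\alpha-1}\tau^j\,d\tau=0\quad\text{for all }j\geq0,\ x\in\omega .
\]
An integrable, exponentially decaying function whose moments all vanish is zero. So $g=0$ on $(0,+\infty)\times\omega$. The component of $\varphi$ in each eigenspace of $\Delta$ therefore vanishes on $\omega$, and $\varphi=0$.

\vskip 5pt
\noindent{\it Step 2. We have $U_m>0$ for large $m$.}
\vskip 5pt
Suppose that $U_m$ has a nonpositive minimum at $x_0$; then $U_m(x_0)\in[-R,0]$. By \eqref{kernel} and $\Delta_\alpha U_m\leq-f(U_m)$, for $0<t\leq1$,
\[
c_0\int_M\big(U_m-U_m(x_0)\big)\leq\frac{(e^{t\Delta_\alpha}U_m-U_m)(x_0)}{t}
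\leq-\frac1t\int_0^t\big(e^{s\Delta_\alpha}f(U_m)\big)(x_0)\,ds .
\]
Letting $t\to0$, we get $c_0\int_MU_m\leq\max_{[-R,0]}|f|$. For large $m$, this contradicts $U_m\geq-R$ and Lemma \ref{lem-min}(iii).

\vskip 5pt
\noindent{\it Step 3. We conclude.}
\vskip 5pt
Given $\mu>0$, let $r$ be the radius in Lemma \ref{lem-loc} for $a=0$. We repeat Step 3 of the proof of Theorem \ref{th1}, and then use Lemmas \ref{lem-cont} and \ref{lem-chain}. This steers every state into $B(0,r)$ in a fixed time, with uniformly bounded controls. If $\|y_0\|\geq r$, then \eqref{bound} gives $\|y(t)\|\leq C\|y_0\|$ during this time. Inside $B(0,r)$, Lemma \ref{lem-loc} with $b=0$ gives the decay rate $\mu$.
\end{proof}

\section{Examples}\label{sec5}
In this section, $f$ is the Allen--Cahn nonlinearity \eqref{AC}.

\vskip 5pt
\noindent\emph{\textbf{Example 1. (Intervals and circles.)}}
If $d=1$, then $m_*<+\infty$ for every $\omega$ and every $\eps$. This agrees with $(b_2)$. By Theorem \ref{th3}, a single localized Brownian motion always produces exponential mixing.

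To see this, we may shrink $\omega$ to a small interior interval. By comparison with spatially constant solutions, $U_m\geq-1$. Suppose that $U_m$ has a nonpositive minimum at $x_m$, for arbitrarily large $m$. The equation excludes $x_m\in\omega$ when $m$ is large. On the component $J$ of $M\setminus\omega$ containing $x_m$, the first integral gives
\[
2\eps^2(U_m')^2\leq(1-U_m^2)^2 .
\]
So $U_m$ cannot reach $1$ on $J$, and $|U_m'|\leq1/\eps$ there. Enter $\omega$ from an endpoint of $J$. As long as $U_m\leq2$, we have $\eps^2U_m''\leq6$. Thus $U_m\leq2$ on a subinterval of $\omega$ whose length is independent of $m$. This contradicts Lemma \ref{lem-min}(iii).

\vskip 5pt
\noindent\emph{\textbf{Example 2. (Unions of balls.)}}
Let $d\geq2$, and let $M$ be a flat torus or the closure of a smooth bounded domain of $\R^d$. Let $\overline\omega$ be contained in a finite union of open Euclidean balls whose closures are embedded, pairwise disjoint, and disjoint from $\partial M$. The complement of these balls is an $h$-set with $h<0$. For small $\eps$, we obtain the following conclusions.
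\begin{itemize}
\item No control steers $-1$ to $0$ or to $+1$, even asymptotically (Theorem \ref{th2}).
\item The set of steady states is disconnected, although $f$ is odd (Lemma \ref{lem-chain}).
\item The equation \eqref{spde} has at least two invariant measures (Theorem \ref{th3}).
\end{itemize}
By Vitali's covering theorem, such a set $\omega$ can fill any proportion of the volume smaller than one. On the two-dimensional torus, it can also meet every geodesic, as the scatterers of a periodic Lorentz gas with finite horizon do. So the geometric control condition for waves is not sufficient here.

\vskip 5pt
\noindent\emph{\textbf{Example 3. (Spherical caps.)}}
Let $M$ be the unit sphere of dimension $d\geq2$, and let $\omega$ be a geodesic ball of radius $r$. For small $\eps$, the system \eqref{sys} is uniformly null controllable if $r>\pi/2$, and is not asymptotically null controllable if $r<\pi/2$.

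In the second case, $\overline\omega$ misses an equator, which is a $0$-set. In the first case, let $Z\subset M\setminus\omega$ be closed and nonempty. There is a point $o$ such that the maximum $r'$ of $\phi:=\dist(\cdot,o)$ on $Z$ lies in $(0,\pi/2)$. At a maximum point, $H_\phi=(d-1)\cot r'>0$. Hence $Z$ is not a $0$-set.

\vskip 5pt
\noindent\emph{\textbf{Example 4. (Thin walls.)}}
Let $M$ be any closed manifold with $d\geq2$. Let $\omega$ be an open neighborhood of the $(d-1)$-skeleton of a sufficiently fine triangulation. A nonempty closed set $Z\subset M\setminus\omega$ meets some open simplex in a compact set which is relatively open in $Z$. On this set, maximize the distance from a nearby point, as in Example 3. Small geodesic spheres have positive mean curvature, so $Z$ is not a $0$-set. Therefore \eqref{sys} is uniformly null controllable for all small $\eps$, although $\omega$ may have arbitrarily small volume.

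\end{document}
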